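\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Superspecial hyperelliptic curves of genus three]{Superspecial hyperelliptic curves of genus three exist in every characteristic $p\geq 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
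We prove that there is a superspecial hyperelliptic curve of genus three in characteristic $p$ if and only if $p\geq 7$.

For $p\geq 13$ the curves come from a one-parameter family of hyperelliptic curves whose Jacobians are isogenous to the cube of a varying elliptic curve. We give the period matrix of this family, and we show that it is the only family of its kind.

It follows that the Hasse--Weil bound is attained in genus three over every finite field of square order and characteristic at least $7$.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective curve over $\overline{\FF}_p$ is \emph{superspecial} if its Jacobian is isomorphic to a product of supersingular elliptic curves. Such curves exist in genus two for all $p\geq 5$ (\cite{IKO}) and in genus three for all $p\geq 3$ (\cite{Oo91}, \cite{Ib}).

Much less is known if the curve of genus three is required to be hyperelliptic. Ekedahl \cite{Ek} showed that this is impossible for $p\leq 5$. Oort \cite{Oo91} found hyperelliptic curves in every odd characteristic with the weaker property of being supersingular. The standard superspecial examples depend on a congruence: $y^2=x^7-x$ needs $p\equiv 3\bmod 4$, and $y^2=x^7-1$ needs $p\equiv 6\bmod 7$. Small primes have been treated by computer (see \cite{OOKYN}). To our knowledge, existence for all $p\geq7$, or even for all large $p$, has been open.

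\subsection*{Superspecial curves.}
Our main result settles this question.

\begin{thm}\label{thm:main}
There is a superspecial hyperelliptic curve of genus three over $\overline{\FF}_p$ if and only if $p\geq 7$. For these primes the number of isomorphism classes of such curves is at least $cp$, where $c>0$ is an absolute constant.
\end{thm}

\subsection*{The family.}
The proof rests on a modular curve which lies inside the hyperelliptic locus. For $\tau$ in the upper half plane $\HH$, put
\begin{equation}\label{eq:Z}
Z(\tau)=\tau T+S,\qquad
T=\begin{pmatrix}3&2&2\\2&3&2\\2&2&4\end{pmatrix},\qquad
S=\frac16\begin{pmatrix}4&0&4\\0&-1&-4\\4&-4&0\end{pmatrix},
\end{equation}
and let $E_\tau=\CC/(\ZZ+\tau\ZZ)$.

\begin{thm}\label{thm:family}
Suppose that $E_\tau$ has no complex multiplication. Then $Z(\tau)$ is a period matrix of a smooth hyperelliptic curve $X_\tau$ of genus three. There is an isogeny from $E_\tau^3$ to the Jacobian of $X_\tau$ whose degree has no prime factor other than $2$ and $3$.
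\end{thm}

The splitting of the Jacobian is not caused by symmetries, since the hyperelliptic involution is the only non-trivial automorphism of these curves (Remark~\ref{rem:aut}). What matters for Theorem~\ref{thm:main} is that the Jacobian has no constant factor. A constant factor would have to be supersingular modulo $p$, and this would restrict $p$.

No other family could have been used.

\begin{thm}\label{thm:unique}
Apart from the curves $X_\tau$, there are only countably many complex hyperelliptic curves of genus three whose Jacobian is isogenous to the cube of an elliptic curve.
\end{thm}

\subsection*{Maximal curves.}
Let $N_q(3)$ be the largest number of rational points on a curve of genus three over $\FF_q$. Ibukiyama \cite{Ib} proved, for odd $p$ and $q=p^{2e}$, that the Hasse--Weil upper bound is attained when $e$ is odd and that the lower bound is attained when $e$ is even. Quadratic twists of hyperelliptic curves remove the condition on $e$.

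\begin{cor}\label{cor:max}
Let $q$ be an even power of a prime $p\geq7$. For each choice of sign there is a hyperelliptic curve of genus three over $\FF_q$ with $q+1\pm6\sqrt q$ rational points. In particular $N_q(3)=q+1+6\sqrt q$.
\end{cor}

\subsection*{Structure of the paper.}
Section~\ref{sec:prelim} lists the known results that we use. In Section~\ref{sec:family}, we deduce from the Jacobi triple product that an even theta constant vanishes at $Z(\tau)$, and we prove Theorem~\ref{thm:family}. In Section~\ref{sec:modp}, we reduce the family modulo $p$. The degree of its Hodge bundle bounds the number of singular fibers, and for $p\geq 13$ this bound is smaller than the number of supersingular points of the base. This leads to Theorem~\ref{thm:main} and Corollary~\ref{cor:max}. In Section~\ref{sec:unique}, we recover \eqref{eq:Z} from the first terms of the expansion at a cusp and prove Theorem~\ref{thm:unique}.

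\subsection*{Notes and references.}
Counting supersingular points on a family with split Jacobians is the method that Ibukiyama, Katsura and Oort \cite{IKO} applied to curves of genus two with extra automorphisms. Restricting Siegel modular forms to curves of the shape $\tau\mapsto\tau T$ is a technique of Poor and Yuen \cite{PY}. The dissections behind Lemma~\ref{lem:dissect} go back to Ramanujan, see \cite[Chapter~16]{Be}.

Theorem~\ref{thm:family} also gives a Shimura curve in the hyperelliptic Torelli locus, which we have not found in the literature. The closest example we know in genus three is \cite[Example~8.1]{LZ}, whose Jacobian has a constant elliptic factor. In genus four, Bouchet, Hanselman, Pieper and Schiavone \cite{BHPS} found a hyperelliptic family over a compact Shimura curve of Mumford type. By a recent result of Chen \cite[Theorem~4.1]{Ch}, which refines work of Lu and Zuo \cite{LZ}, a hyperelliptic Shimura curve with a cusp has moving part of rank at most three. Our family shows that this bound is attained.

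\section{Preliminaries}\label{sec:prelim}

We write $\ee(z)=\exp(2\pi i z)$ and $\omega=\ee(1/3)$, and we put $M[x]=x^{t}Mx$ for a symmetric matrix $M$.

\subsection{Theta constants}\label{sec:theta}
For $Z$ in the Siegel upper half space of degree three, let $A_Z=\CC^3/(\ZZ^3+Z\ZZ^3)$ with its principal polarization. For $a,b\in\{0,1\}^3$, put
\[\theta[a,b](Z)=\sum_{x\in\ZZ^3+a/2}\exp\bigl(\pi i(Z[x]+b\cdot x)\bigr).\]
This theta constant is \emph{even} if $a\cdot b$ is even. In that case the terms of $x$ and $-x$ agree.

A principally polarized abelian variety is \emph{decomposable} if it is a non-trivial polarized product, or equivalently if it has an idempotent endomorphism, other than $0$ and $1$, that is fixed by the Rosati involution. Over an algebraically closed field, a principally polarized threefold is the Jacobian of a smooth curve if and only if it is indecomposable \cite{OU}. Over $\CC$, this curve is hyperelliptic if and only if an even theta constant vanishes \cite{Ig}.

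\subsection{Families of hyperelliptic curves}
Let $\pi\colon\cC\to B$ be a family of stable curves of genus three with smooth hyperelliptic generic fiber. Here $B$ is a smooth projective curve over an algebraically closed field of characteristic different from $2$. The Cornalba--Harris equality (\cite{CH}, and \cite{Ya} in positive characteristic) reads
\begin{equation}\label{eq:CH}
28\deg\pi_*\omega_{\cC/B}=3\xi_0+8\xi_1+8\delta_1 .
\end{equation}
The numbers $\xi_0,\xi_1\geq0$ count non-separating nodes of the fibers. The number $\delta_1$ counts the separating nodes, each with its thickness, which is a positive integer.

\subsection{Modular curves}\label{sec:modular}
Let $N\geq3$, and let $Y(N)$ be the moduli scheme over $\ZZ[1/N,\zeta_N]$ of elliptic curves with a basis of the $N$-torsion whose Weil pairing is $\zeta_N$. It is smooth with geometrically connected fibers. The universal curve $\cE$ has semistable reduction on the compactification $X(N)$. Let $d>0$ be the degree of its Hodge line bundle on a geometric fiber of $X(N)$. This degree does not depend on the fiber.

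In characteristic $p\nmid N$, the Hasse invariant has weight $p-1$, has only simple zeros, and does not vanish at the cusps \cite[Section~12.4]{KM}. Hence a geometric fiber of $Y(N)$ has exactly $(p-1)d$ supersingular points.

\subsection{Superspecial curves}\label{sec:ss}
An abelian variety is a product of supersingular elliptic curves if and only if its $a$-number equals its dimension \cite{Oo75}. The property is therefore preserved by isogenies of degree prime to $p$, and a curve is superspecial if and only if its Cartier operator vanishes.

We use two results of Ekedahl \cite[Theorem~1.1 and its proof]{Ek}. A superspecial hyperelliptic curve of genus $g\geq2$ satisfies $2g+1\leq p$. Every superspecial curve has a model over $\FF_{p^2}$ on whose Jacobian the Frobenius acts as $p$ or as $-p$.

\section{A modular curve in the hyperelliptic locus}\label{sec:family}

The goal of this section is Theorem~\ref{thm:family}. We abbreviate $A_\tau=A_{Z(\tau)}$ and $\Lambda_\tau=\ZZ^3+Z(\tau)\ZZ^3$. For $x=(x_1,x_2,x_3)$ we put
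\[x_4=-x_1-x_2-x_3,\qquad u=x_1+x_2,\qquad s=x_1-x_2,\qquad t=x_3-x_4 .\]
In these coordinates
\begin{equation}\label{eq:forms}
T[x]=x_1^2+x_2^2+2x_3^2+2x_4^2=\tfrac12(3u^2+s^2+2t^2),\qquad S[x]=\tfrac12x_2^2+\tfrac23st .
\end{equation}

\subsection{The theta identity}

\begin{prop}\label{prop:theta}
The even theta constant with $a=(1,1,1)$ and $b=0$ vanishes at $Z(\tau)$ for every $\tau\in\HH$.
\end{prop}

We will express this theta constant through two series in one variable. Write $(a;w)=\prod_{n\geq0}(1-aw^n)$ and $(a,b,c;w)=(a;w)(b;w)(c;w)$. For $|z|<1$, the Jacobi triple product gives
\begin{equation}\label{eq:products}
\begin{split}
\Phi(z)&:=\sum_{n\in\ZZ}(-1)^nz^{n^2}=(z;z)(z;z^2),\\
\Psi(z)&:=\sum_{n>0\text{ odd}}z^{(n^2-1)/8}=\frac{(z^2;z^2)}{(z;z^2)}.
\end{split}
\end{equation}
We split $\Phi=\Phi_0+\Phi_1$ and $\Psi=\Psi_0+\Psi_1$, where the index $0$ marks the terms with $3\mid n$.

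\begin{lem}\label{lem:dissect}
With $\kappa(z)=(z^3;z^6)$, we have $\Phi_0=\kappa\Psi_1$ and $\Phi_1=-2\kappa\Psi_0$.
\end{lem}

\begin{proof}
Put $w=z^3$. By \eqref{eq:products} and the triple product,
\begin{align*}
\Phi_0&=\Phi(w^3)=(w^3;w^3)(w^3;w^6),\\
\Phi_1&=-2z\sum_{k\in\ZZ}(-1)^kw^{3k^2+2k}=-2z\,(w,w^5,w^6;w^6),\\
\Psi_0&=z\,\Psi(w^3)=z\,(w^6;w^6)/(w^3;w^6),\\
\Psi_1&=\sum_{k\in\ZZ}w^{k(3k+1)/2}=(-w,-w^2,w^3;w^3).
\end{align*}
The second claim follows from $\kappa=(w,w^3,w^5;w^6)$. Euler's identity $(w;w^2)=1/(-w;w)$, applied to $w$ and to $w^3$, gives $\kappa\Psi_1=(w^3;w^3)/(-w^3;w^3)=\Phi_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
Put $y^{1/8}=\ee(\tau/4)$, and let $\varepsilon(m)=(-1)^{(m^2-1)/8}$ for odd $m$. The vectors $x\in(\ZZ+\frac12)^3$ correspond to the integer triples $(u,s,t)$ with $s\equiv t\not\equiv u\bmod2$, and $2x_2=u-s$. By \eqref{eq:forms}, the theta constant is $\ee(1/16)$ times
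\[\Theta=\sum_{u,s,t}\varepsilon(u-s)\,\omega^{st}\,y^{(3u^2+s^2+2t^2)/8}.\]

Averaging over the sign of $t$ replaces $\omega^{st}$ by $c(st)$, where $c(n)=1$ if $3\mid n$ and $c(n)=-\frac12$ otherwise. Averaging next over the sign of $s$ replaces $\varepsilon(u-s)$ by $\frac12(\varepsilon(u-s)+\varepsilon(u+s))$. For $m$ odd and $n$ even, the number $\frac12(\varepsilon(m-n)+\varepsilon(m+n))$ equals $(-1)^{n/4}\varepsilon(m)$ if $4\mid n$, and it is zero otherwise. Separating odd and even $u$, we get
\begin{align*}
\Theta={}&\sum_{u\text{ odd}}\varepsilon(u)y^{3u^2/8}\sum_{m,n\in\ZZ}c(mn)(-1)^my^{2m^2+n^2}\\
&+\sum_{k\in\ZZ}(-1)^ky^{6k^2}\sum_{s,t\text{ odd}}c(st)\varepsilon(s)y^{(s^2+2t^2)/8}.
\end{align*}
For two split series $f=f_0+f_1$ and $g=g_0+g_1$, define
\[\langle f,g\rangle=f_0g_0+f_0g_1+f_1g_0-\tfrac12f_1g_1 .\]
The formula for $\Theta$ becomes
\begin{equation}\label{eq:Theta}
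\frac{\Theta}{2y^{3/8}}=\Psi(-y^3)\,\bigl\langle\Phi(y^2),\Phi(-y)\bigr\rangle+2\,\Phi(y^6)\,\bigl\langle\Psi(y^2),\Psi(-y)\bigr\rangle .
\end{equation}

The substitution $(f_0,f_1)\mapsto(f_1,-2f_0)$, made in both arguments, multiplies $\langle f,g\rangle$ by $-2$. So Lemma~\ref{lem:dissect} gives
\[\bigl\langle\Phi(y^2),\Phi(-y)\bigr\rangle=-2\kappa(y^2)\kappa(-y)\bigl\langle\Psi(y^2),\Psi(-y)\bigr\rangle .\]
Finally, by \eqref{eq:products},
\[\Psi(-y^3)\,\kappa(y^2)\,\kappa(-y)=\frac{(y^6;y^6)}{(-y^3;y^6)}\,(y^6;y^{12})\,(-y^3;y^6)=\Phi(y^6).\]
Thus the two terms of \eqref{eq:Theta} cancel.
\end{proof}

\subsection{The isogeny and the polarization}\label{sec:isogeny}

Let $H_\tau=(\ZZ+\tau\ZZ)^3$. The matrix $6S$ is integral, so $\Lambda_\tau$ contains $6\tau T\ZZ^3$. Since $\det T=12$, we have
\[72H_\tau\subset\Lambda_\tau\subset\tfrac16H_\tau .\]
Multiplication by $72$ on $\CC^3$ therefore induces an isogeny
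\begin{equation}\label{eq:isogeny}
E_\tau^3\to A_\tau\qquad\text{with kernel}\qquad G=\tfrac1{72}\Lambda_\tau/H_\tau\subset E_\tau[432]^3 .
\end{equation}
In the coordinates given by the basis $1,\tau$, the group $G$ does not depend on $\tau$. The principal polarization of $A_\tau$ pulls back to the product polarization composed with the integral matrix $M=72^2T^{-1}$. The only primes that divide $\det M$ are $2$ and $3$.

\begin{lem}\label{lem:indec}
If $E_\tau$ has no complex multiplication, then $A_\tau$ is indecomposable.
\end{lem}

\begin{proof}
An endomorphism of $A_\tau$ acts on $\CC^3$ by a rational matrix, so it preserves $\Lambda_\tau\cap\RR^3=\ZZ^3$. If it is an idempotent fixed by the Rosati involution, then its transpose is an integral projector which is orthogonal for $T$. Hence it is enough to show that the lattice $(\ZZ^3,T)$ has no orthogonal splitting.

By \eqref{eq:forms}, this lattice consists of the vectors in $\ZZ^4$ with coordinate sum zero, with the norm $x_1^2+x_2^2+2x_3^2+2x_4^2$. Its minimum is $2$, so a vector of norm less than $4$ lies in one summand of any splitting. In the standard basis of $\ZZ^4$, the vectors $e_i-e_j$ with $i\leq2<j$ have norm $3$, and none of them is orthogonal to the vector $e_1-e_2$ of norm $2$. They therefore lie in the same summand, and they generate the lattice.
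\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Lemma~\ref{lem:indec} and Section~\ref{sec:theta}, the threefold $A_\tau$ is the Jacobian of a smooth curve. This curve is hyperelliptic by Proposition~\ref{prop:theta}. The isogeny is \eqref{eq:isogeny}.
\end{proof}

\begin{rem}\label{rem:aut}
If $E_\tau$ has no complex multiplication, then an automorphism of $X_\tau$ gives an isometry of $(\ZZ^3,T)$ that preserves $S$ modulo integral matrices. An isometry preserves the shortest vectors $\pm(e_1-e_2)$, and also the shortest vectors $\pm(e_3-e_4)$ of their orthogonal complement. So it acts on $u,s,t$ by signs. By \eqref{eq:forms}, only $\pm1$ preserve $S$ modulo integral matrices.
\end{rem}

\section{Reduction modulo $p$}\label{sec:modp}

We now prove Theorem~\ref{thm:main} and Corollary~\ref{cor:max}.

\subsection{An integral model}
Let $N=1296=3\cdot432$ and $Y=Y(N)$. Through the level structure, the group $G$ of \eqref{eq:isogeny} defines a constant subgroup scheme of $\cE^3$ over $Y$. Put
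\[\cA=\cE^3/G .\]
The polarization of $\cE^3$ given by $M$ has finite \'etale kernel, because $6$ is invertible on $Y$. The group $G$ is a maximal isotropic subgroup of this kernel, since this holds in the complex fibers above and $Y$ is connected. So the polarization descends to a principal polarization of $\cA$. The group scheme $\cA[3]$ is constant, being a subquotient of $\cE[N]^3$.

Fix a prime $p\geq5$. Let $k=\overline{\FF}_p$, and embed $\ZZ[1/6,\zeta_N]$ in the ring $W$ of Witt vectors of $k$.

\begin{prop}\label{prop:modp}
There is a family $\pi\colon\cC\to X(N)_k$ of stable curves of genus three, with smooth hyperelliptic generic fiber, whose Jacobian over $Y_k$ is $\cA_k$. It satisfies $\deg\pi_*\omega_{\cC/X(N)_k}=3d$.
\end{prop}

We first check that the reduction does not become a product.

\begin{lem}\label{lem:indecp}
The geometric generic fiber of $\cA_k\to Y_k$ is indecomposable.
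\end{lem}

\begin{proof}
Let $\eta$ be a geometric point of $Y$, of any characteristic, with $\End(\cE_\eta)=\ZZ$. Then $\End(\cA_\eta)$ consists of the $3\times3$ matrices over $\ZZ[1/6]$ that preserve the Tate modules $T_\ell(\cA_\eta)\subset T_\ell(\cE_\eta)^3\otimes\QQ$ for $\ell=2,3$. Choose bases of $T_\ell(\cE_\eta)$ that lift the level structure. In these bases the two lattices are determined by $G$. The Rosati involution is $e\mapsto M^{-1}e^tM$. Hence the ring with involution $\End(\cA_\eta)$ does not depend on $\eta$.

This applies to the geometric generic point of $Y_k$, where the $j$-invariant is transcendental over $\FF_p$. It also applies to the complex points of Lemma~\ref{lem:indec}, where the ring has no non-trivial symmetric idempotent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:modp}]
Let $\cO$ be the local ring of $Y_W$ at the generic point of $Y_k$. It is a discrete valuation ring with residue field $K=k(Y_k)$, and its fraction field $F$ has characteristic zero.

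Theorem~\ref{thm:family}, applied to a $\tau$ with transcendental $j$-invariant, shows that $\cA_{\overline F}$ is the Jacobian of a hyperelliptic curve. The hyperelliptic involution acts as $-1$ on the Jacobian. So, by Torelli's theorem, exactly one $\overline F$-point of the fine moduli scheme of smooth curves with level-$3$ structure lies over $\cA_{\overline F}$ with its level structure. This point is Galois invariant, and therefore it is an $F$-point.

After a finite extension of $F$, the curve has a stable model over a discrete valuation ring $\cO'$ that dominates $\cO$. The Jacobian of this model is $\cA_{\cO'}$. The special fiber is thus of compact type, and it is smooth by Lemma~\ref{lem:indecp}. It is hyperelliptic, as a smooth specialization of a hyperelliptic curve. Hence our $F$-point extends over $\cO'$, and then also over $\cO=\cO'\cap F$. Its reduction is a smooth hyperelliptic curve over $K$ with Jacobian $\cA_K$.

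Since $\cA_K$ is isogenous to $\cE_K^3$, it has semistable reduction at every point of $X(N)_k$. By \cite[Theorem~2.4]{DM}, the curve extends to a stable family over $X(N)_k$, without base change. The Jacobian of this family is the identity component of the N\'eron model of $\cA_K$. The isogeny $\cE_K^3\to\cA_K$ has degree prime to $p$, so it induces an isomorphism between the Lie algebras of the N\'eron models. Therefore the Hodge bundle of $\cC$ is the sum of three copies of that of $\cE$.
\end{proof}

\subsection{Counting the fibers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The condition $p\geq7$ is necessary by Ekedahl's bound.

Let $p\geq13$, and consider the family of Proposition~\ref{prop:modp}. A fiber over a point of $Y_k$ is of compact type. So it is either smooth and hyperelliptic, or it has a separating node. By \eqref{eq:CH}, the number of fibers of the second kind is at most
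\[\delta_1\leq\frac{28}{8}\cdot3d=\frac{21}{2}\,d .\]
On the other hand, $Y_k$ has $(p-1)d$ supersingular points. Hence at least
\begin{equation}\label{eq:count}
\Bigl(p-\frac{23}{2}\Bigr)d>0
\end{equation}
supersingular points carry a smooth hyperelliptic fiber. The Jacobian of such a fiber is a quotient of the cube of a supersingular elliptic curve by a group of order prime to $p$. By Section~\ref{sec:ss}, the fiber is superspecial.

For $p=7$ and $p=11$ we use the known example $y^2=x^7-x$. Its Cartier--Manin matrix consists of the coefficients of $x^{ip-j}$ in $(x^7-x)^{(p-1)/2}$, for $1\leq i,j\leq3$. Every exponent in this polynomial is congruent to $(p-1)/2$ modulo $6$. A non-zero entry would need $i-j\equiv3\bmod 6$ if $p=7$, and $i+j\equiv1\bmod 6$ if $p=11$. Both are impossible, so the curve is superspecial.

It remains to count isomorphism classes. The family $\cA$ defines a morphism from $Y$ to the coarse moduli scheme of principally polarized threefolds over $\ZZ[1/6,\zeta_N]$. It is non-constant on each geometric fiber of $Y$, because $\cA$ degenerates at the cusps. So it is a quasi-finite morphism of Noetherian schemes, and the cardinalities of its geometric fibers are bounded independently of $p$. Together with \eqref{eq:count}, this gives the lower bound $cp$.
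\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
By Section~\ref{sec:ss}, a curve from Theorem~\ref{thm:main} has a model over $\FF_{p^2}$ with Frobenius $\pm p$. Over $\FF_q$ its Frobenius is $\sqrt q$ or $-\sqrt q$. The quadratic twist over $\FF_q$ has the opposite sign.
\end{proof}

\section{Uniqueness of the family}\label{sec:unique}

In this section we start from an arbitrary family of period matrices $Z'(\tau)=\tau T'+S'$, where $T'$ and $S'$ are real symmetric and $T'$ is positive definite. We call two such families \emph{equivalent} if they differ by a change of basis in $\mathrm{GL}_3(\ZZ)$, the addition of an integral symmetric matrix, and a substitution $\tau\mapsto\lambda\tau+\mu$ with $\lambda>0$ and $\mu\in\RR$. Equivalent families consist of the same polarized abelian varieties.

\begin{prop}\label{prop:unique}
Suppose that an even theta constant vanishes at $Z'(\tau)$ for all $\tau$, and that some $A_{Z'(\tau)}$ is indecomposable. Then $Z'$ is equivalent to the family \eqref{eq:Z}.
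\end{prop}

The theta constant is a series in real powers of $q=\ee(\tau)$ with a discrete set of exponents, and each of its coefficients must vanish. We use these conditions first to find the shape of $T'$, and then to find the remaining parameters.

\subsection{Conditions from the shortest vectors}

\begin{lem}\label{lem:shape}
Under the hypotheses of Proposition~\ref{prop:unique}, we may assume that $a=(1,1,1)$, that $b=0$, and that
\[T'[x]=\ell_1x_1^2+\ell_2x_2^2+\ell_3x_3^2+\ell_4x_4^2\qquad\text{with all }\ell_i>0 .\]
\end{lem}

\begin{proof}
The leading coefficient vanishes, so the coset $\ZZ^3+a/2$ has two shortest vectors $x$ and $x'\neq\pm x$. The rectangle with vertices $\pm x,\pm x'$ contains no other point of the coset. Hence its sides $x+x'$ and $x-x'$ can be taken as the first and third vectors of a basis of $\ZZ^3$. Then $T'_{13}=0$, and the coset consists of the $(\xi,n,\eta)$ with $\xi,\eta\in\ZZ+\frac12$ and $n\in\ZZ$. Evenness means $b_1=b_3$. We have $(-1)^n=(-1)^{n^2}$, and $\ee(\xi\eta)$ is a constant multiple of $(-1)^{\xi+\eta}$. So we can reach $b=0$ by adding an integral matrix to $S'$.

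Completing squares, write
\[T'[\xi,n,\eta]=\alpha(\xi+rn)^2+\gamma(\eta+r'n)^2+mn^2,\qquad \alpha,\gamma,m>0 .\]
We may suppose that the basis was chosen with $0\leq r,r'\leq\frac12$. Put $\nu(z)=\{z\}(1-\{z\})$, where $\{z\}$ is the fractional part. For fixed $n$, the minimum of $T'$ is $\frac14(\alpha+\gamma)+h(n)$, with
\[h(n)=mn^2-\alpha\,\nu(rn)-\gamma\,\nu(r'n)\geq0 .\]
Since $\nu(nz)\leq n\nu(z)$ for $n\geq 1$, we have
\begin{equation}\label{eq:layers}
h(-n)=h(n)\geq n(n-1)m+n\,h(1)>h(1)\qquad\text{for }n\geq2 .
\end{equation}

Suppose that $S'_{13}$ is an odd integer. Then the theta constant is a non-zero multiple of
\[\sum_{n\in\ZZ}\exp(\pi in^2Z'_{22})\,\vartheta(nZ'_{12},Z'_{11})\,\vartheta(nZ'_{23},Z'_{33}),\]
where $\vartheta(z,\tau)=\sum_{\xi\in\ZZ+1/2}\exp(\pi i(\xi^2\tau+2\xi z+\xi))$ is odd in $z$. The term $n=0$ vanishes, and the terms $n=\pm1$ agree. By \eqref{eq:layers}, the coefficient of the smallest exponent must vanish in one of the two factors with $n=1$, say in $\vartheta(Z'_{12},Z'_{11})$. For $r>0$ this coefficient has modulus one. For $r=0$ it has modulus $2|\sin\pi S'_{12}|$. So $Z'_{12}$ and $Z'_{13}$ are constant integers, and every $A_{Z'(\tau)}$ is decomposable. This is excluded.

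The four shortest vectors with $n=0$ therefore give a non-zero contribution, of modulus $4|\cos(\pi S'_{13}/2)|$. It has to be cancelled, so $h(1)=0$ by \eqref{eq:layers}. This means $m=\alpha r(1-r)+\gamma r'(1-r')$. Hence $T'[x]=\sum\ell_ix_i^2$, where
\[(x_1,\dots,x_4)=(\xi,\,-\xi-n,\,-\eta,\,\eta+n),\quad
(\ell_1,\dots,\ell_4)=(\alpha(1-r),\,\alpha r,\,\gamma(1-r'),\,\gamma r').\]
The $x_i$ have sum zero, any three of them are coordinates on $\ZZ^3$, and the coset is given by $x_i\in\ZZ+\frac12$. At most one $\ell_i$ vanishes, because $m>0$.

If one vanishes, we relabel so that $\ell_4=0$. Then $T'$ is diagonal in $x_1,x_2,x_3$, and the leading coefficient is a non-zero multiple of
\[\prod_{i<j}\cos(\pi S'_{ij}/2)-\sqrt{-1}\prod_{i<j}\sin(\pi S'_{ij}/2).\]
Its vanishing forces two of $S'_{12},S'_{13},S'_{23}$ to be integers. Again every $A_{Z'(\tau)}$ would be decomposable.
\end{proof}

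\subsection{Determination of the period matrix}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Apply Lemma~\ref{lem:shape}. After reordering the $x_i$ and rescaling $\tau$, we have $1=\ell_1\leq\ell_2\leq\ell_3\leq\ell_4$. Put $v=x_1+x_3$ and $w=x_1+x_4$, so that $v^2-w^2=st$. The forms $x_1^2,\dots,x_4^2,v^2,w^2$ are a basis of the ternary quadratic forms. So we can write
\[Z'[x]=\sum_{i=1}^4\tau_ix_i^2+\beta v^2+\beta'w^2,\qquad \tau_i\in\ell_i\tau+\RR,\quad\beta,\beta'\in\RR .\]
Put $q_i=\ee(\tau_i)=\zeta_iq^{\ell_i}$, where $|\zeta_i|=1$. With $X_i=2x_i$ and $n_i=(X_i^2-1)/8$, the theta constant is a non-vanishing factor times
\[F=\sum_{\pm x}\exp\bigl(\pi i(\beta v^2+\beta'w^2)\bigr)\,q_1^{n_1}q_2^{n_2}q_3^{n_3}q_4^{n_4},\]
where each pair $\pm x$ is counted once.

The constant term is $1+\exp(\pi i\beta)+\exp(\pi i\beta')$, so $\{\beta,\beta'\}\equiv\{\frac23,-\frac23\}\bmod2$. The linear part of $F$ is then $q_1+\dots+q_4$, which shows that $\ell_2=1$. Exchanging $x_1$ and $x_2$ exchanges $v^2$ and $w^2$, so we may take $\beta=-\beta'=\frac23$. Listing the vectors with $\sum n_i\leq2$, we find
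\[F=\sum_{i=1}^4q_i+2(q_1q_2+q_3q_4)+2\omega^2(q_1q_3+q_2q_4)+2\omega(q_1q_4+q_2q_3)+\cdots,\]
where the omitted terms have degree at least three. Let $j$ be the number of indices with $\ell_i=1$. The coefficient of $q$ gives $\zeta_1+\dots+\zeta_j=0$.

\emph{The case $j=4$.} The $\zeta_i$ form two opposite pairs $\pm\zeta$ and $\pm\zeta'$. The three brackets in $F$ are $q^2$ times $-\zeta^2-\zeta'^2$, $2\zeta\zeta'$ and $-2\zeta\zeta'$, in some order. These numbers lie on the line $\zeta\zeta'\RR$ and are not all equal. But collinear points with $z_1+\omega^2z_2+\omega z_3=0$ coincide. So the coefficient of $q^2$ is not zero.

\emph{The case $j=3$.} If $(q_2,q_3)=(\omega q_1,\omega^2q_1)$, then the coefficient of $q^2$ is $6\omega\zeta_1^2$ or $6\omega\zeta_1^2+\zeta_4$, and neither is zero. Otherwise $(q_2,q_3)=(\omega^2q_1,\omega q_1)$. The term of $x$ in $F$ is then $\omega^{\rho}q_1^{n_1+n_2+n_3}q_4^{n_4}$. Using $n_i\equiv1-X_i^2\bmod 3$, we get
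\[\rho=2n_2+n_3+v^2-w^2\equiv(X_1-X_3)^2-X_3X_4\pmod3 .\]
The permutation $(X_1,X_2,X_3)\mapsto(X_2,X_3,X_1)$ increases $\rho$ by $X_4^2$ modulo $3$. Hence the terms with $3\nmid X_4$ cancel in threes. Among the other terms, $q_4$ is the only one of lowest order. So $F\neq0$.

\emph{The case $j=2$.} Here $q_2=-q_1$, and the coefficient of $q^2$ gives
\[\sum_{\ell_i=2}\zeta_i=2\zeta_1^2 .\]
This forces $q_3=q_4=q_1^2$. Thus $\tau_2\equiv\tau_1+\frac12$ and $\tau_3\equiv\tau_4\equiv2\tau_1$ modulo $\ZZ$. By \eqref{eq:forms}, the matrix $Z'(\tau)-Z(\tau_1)$ is integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $X$ be a hyperelliptic curve whose Jacobian is isogenous to $E_{\tau_0}^3$. By Torelli's theorem, only countably many $X$ arise from elliptic curves with complex multiplication, so we may assume that $E_{\tau_0}$ has none.

Then $H_1(X,\QQ)=(\QQ+\tau_0\QQ)\otimes U$, and the intersection form is the product of the form of $E_{\tau_0}$ and a symmetric form on $U$. In particular $1\otimes U$ is Lagrangian. Choose a symplectic basis of $H_1(X,\ZZ)$ whose first half spans this subspace. The period matrix of $X$ is then $\tau_0T'+S'$, where $T'$ and $S'$ are rational and symmetric and $T'$ is positive definite. Some even theta constant vanishes at this matrix.

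There are countably many choices of $T'$, $S'$ and the characteristic. A choice for which the theta constant does not vanish identically in $\tau$ leaves countably many values of $\tau_0$. For the remaining choices, Proposition~\ref{prop:unique} and Torelli's theorem show that $X$ is one of the curves $X_\tau$.
\end{proof}

\begin{thebibliography}{OOKYN}

\bibitem[Be]{Be} B.~C. Berndt, \emph{Ramanujan's notebooks, Part III}, Springer, 1991.

\bibitem[BHPS]{BHPS} T.~Bouchet, J.~Hanselman, A.~Pieper and S.~Schiavone, \emph{Mumford-type Shimura curves contained in the Torelli locus}, arXiv:2510.00093.

\bibitem[Ch]{Ch} J.~Chen, \emph{On the Coleman--Oort conjecture}, arXiv:2612.29287.

\bibitem[CoHa]{CH} M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988), 455--475.

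\bibitem[DM]{DM} P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem[Ek]{Ek} T.~Ekedahl, \emph{On supersingular curves and abelian varieties}, Math. Scand. \textbf{60} (1987), 151--178.

\bibitem[Ib]{Ib} T.~Ibukiyama, \emph{On rational points of curves of genus $3$ over finite fields}, T\^ohoku Math. J. \textbf{45} (1993), 311--329.

\bibitem[IKO]{IKO} T.~Ibukiyama, T.~Katsura and F.~Oort, \emph{Supersingular curves of genus two and class numbers}, Compositio Math. \textbf{57} (1986), 127--152.

\bibitem[Ig]{Ig} J.~Igusa, \emph{Modular forms and projective invariants}, Amer. J. Math. \textbf{89} (1967), 817--855.

\bibitem[KM]{KM} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton University Press, 1985.

\bibitem[LZ]{LZ} X.~Lu and K.~Zuo, \emph{The Oort conjecture on Shimura curves in the Torelli locus of curves}, arXiv:1405.4751.

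\bibitem[OOKYN]{OOKYN} R.~Ohashi, H.~Onuki, M.~Kudo, R.~Yoshizumi and K.~Nuida, \emph{Listing superspecial curves of genus three using Richelot isogeny graphs}, arXiv:2401.10500.

\bibitem[Oo75]{Oo75} F.~Oort, \emph{Which abelian surfaces are products of elliptic curves?}, Math. Ann. \textbf{214} (1975), 35--47.

\bibitem[Oo91]{Oo91} F.~Oort, \emph{Hyperelliptic supersingular curves}, Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89, Birkh\"auser, 1991, 247--284.

\bibitem[OU]{OU} F.~Oort and K.~Ueno, \emph{Principally polarized abelian varieties of dimension two or three are Jacobian varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{20} (1973), 377--381.

\bibitem[PY]{PY} C.~Poor and D.~S. Yuen, \emph{Restriction of Siegel modular forms to modular curves}, Bull. Austral. Math. Soc. \textbf{65} (2002), 239--252.

\bibitem[Ya]{Ya} K.~Yamaki, \emph{Cornalba--Harris equality for semistable hyperelliptic curves in positive characteristic}, Asian J. Math. \textbf{8} (2004), 409--426.

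\end{thebibliography}
\end{document}
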